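\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem,hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cp}{\mathbb{C}P}
\newcommand{\ogw}{\overline{OGW}\!}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\OC}{\mathcal{OC}}

\title{Finiteness theorems for Lagrangian rational homology spheres in Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

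\begin{abstract}
Let $X$ be a toric Fano manifold other than projective space, or a complete flag manifold, of odd complex dimension at least three and with its monotone K\"ahler form. We show that the spin Lagrangian rational homology spheres in $X$ have only finitely many disk potentials, and that only finitely many spin lens spaces admit a Lagrangian embedding in $X$. Nothing is assumed about Floer cohomology.

The open WDVV equations produce a monodromy invariant vector of Dubrovin's second structure connection along the graph of the disk potential. This graph is covered by rational curves. We prove that, for a variation of Hodge structure with generically finite period map and strongly irreducible monodromy, the rational curves that carry an invariant vector are not Zariski dense.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Which rational homology spheres occur as Lagrangian submanifolds of a given Fano manifold, and what can their open Gromov-Witten invariants be? Hollands, Kosloff, Sela, Shu and Solomon~\cite{HKSSS} computed these invariants for the Chiang Lagrangian in $\cp^3$. They found the corresponding solution of the open WDVV equations to be unexpectedly rigid, and they asked how general such rigidity is. We prove that for a large class of Fano manifolds with $b_2\geq 2$ the equations allow only finitely many disk potentials. As a consequence, these manifolds contain only finitely many spin Lagrangian lens spaces up to diffeomorphism.

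\subsection{Invariants}
Let $X$ be a Fano manifold of complex dimension $n$, with a K\"ahler form in the class $c_1=c_1(X)$. Put $\T=\operatorname{Hom}(H_2(X;\Z),\C^*)$ and write $q^d$ for the function on $\T$ defined by $d\in H_2(X;\Z)$. The small quantum product $*$ is a family of products on $H=H^*(X;\C)$ parameterized by $q\in\T$. Set
\[
\chi(\lambda,q)=\det(\lambda-c_1*),\qquad
\varpi(\lambda,q)=\frac1\lambda+\sum_{c_1\cdot d\geq 2}(c_1\cdot d)!\,\langle\psi^{c_1\cdot d-2}\,pt\rangle_{d}\,\frac{q^d}{\lambda^{1+c_1\cdot d}}.
\]
The series $\varpi$ is the regularized quantum period. Its coefficients are genus zero descendant Gromov-Witten invariants.

\begin{dfn}\label{dfn:adm}
We call $X$ \textbf{admissible} if $n\geq3$ is odd and the following conditions hold.
\begin{enumerate}
\item\label{it:gen} $H^*(X;\Z)$ is torsion free, $H^*(X;\Q)$ is generated by $H^2$, and $b_2(X)\geq 2$.
\item\label{it:ss} The algebra $(H,*)$ is semisimple for generic $q$.
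\item\label{it:mirror} There is a Laurent polynomial $f_q(x)$, with coefficients regular on $\T$, such that for every $k\geq0$ the coefficient of $\lambda^{-k-1}$ in $\varpi$ is the constant term of $f_q^k$.
\end{enumerate}
\end{dfn}
Conditions~\ref{it:ss} and~\ref{it:mirror} hold for toric Fano manifolds~\cite{OT,Giv98} and for the manifolds of complete flags in $\C^k$~\cite{Kostant,Giv97,BCKS}. They are preserved by products. So all these manifolds, apart from projective spaces, are admissible when their dimension is odd and at least three.

Let $L\subset X$ be a spin Lagrangian with the rational cohomology of $S^n$, and put $\Pi=H_2(X,L;\Z)$. For admissible $X$ there is an exact sequence
\[
0\to H_2(X;\Z)\to\Pi\xrightarrow{\ \partial\ }H_1(L;\Z)\to0
\]
with $H_1(L;\Z)$ finite. Thus $\Pi\otimes\Q=H_2(X;\Q)$, the Maslov index of $\beta\in\Pi$ is $2c_1\cdot\beta$, and $L$ is monotone. For $\beta$ of Maslov index two, let $n_\beta\in\Z$ be the signed number of pseudoholomorphic disks in the class $\beta$ through a generic point of $L$. The \textbf{disk potential} is
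\[
W=W_L=\sum_\beta n_\beta\,q^\beta\in\Z[\Pi].
\]
We orient moduli spaces so that $n_\beta=-\ogw_{\beta,1}$, where $\ogw$ denotes the invariants of Solomon and Tukachinsky~\cite{ST1,ST2}. That no correction terms enter here is a case of~\cite[Theorem~4]{HKSSS}.

\subsection{Statement of results}
\begin{thm}\label{thm:potential}
Let $X$ be admissible. There is a non-zero polynomial $P\in\C[\T][\lambda]$ such that
\[
P(W_L,q)=0
\]
for every spin Lagrangian rational homology sphere $L\subset X$. Moreover, there are a constant $C$ and a finite set $\mathcal E\subset H_2(X;\Q)$ such that for every such $L$ the following hold.
\begin{enumerate}
\item $\sum_\beta|n_\beta|\leq C$.
\item Every class $\beta$ with $n_\beta\neq0$ maps to $\mathcal E$.
\item The boundaries of these classes generate a subgroup $\Gamma_0\subset H_1(L;\Z)$ of order at most $C$.
\end{enumerate}
\end{thm}
In other words, only finitely many disk potentials occur, up to isomorphism of the group generated by $H_2(X;\Z)$ and the exponents of $W_L$.

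\begin{thm}\label{thm:lens}
Let $X$ be admissible.
\begin{enumerate}
\item\label{it:lens} Up to diffeomorphism, only finitely many spin lens spaces admit a Lagrangian embedding in $X$.
\item\label{it:exp} If $n=3$, there is a positive integer that annihilates $H_1(L;\Z)$ for every Lagrangian rational homology sphere $L\subset X$ with $\chi(W_L,q)\neq0$ in $\Z[\Pi]$.
\end{enumerate}
\end{thm}
A lens space is always spin if $n\equiv3\pmod 4$ or if its fundamental group has odd order. In particular, each of $(\cp^1)^3$, $\cp^1\times\cp^2$ and the flag manifold of $\C^3$ contains only finitely many Lagrangian lens spaces up to diffeomorphism.

The proofs rest on a result in Hodge theory. By a \textbf{rational curve} in a variety $B$ we mean a non-constant morphism $f$ from a Zariski open subset of $\cp^1$ to $B$.

\begin{thm}\label{thm:vhs}
Let $B$ be a smooth connected quasi-projective variety. Let $\V$ be a polarizable integral variation of Hodge structure on $B$ whose period map is an immersion at some point. Let $M$ be a complex local system on $B$ with the following property.
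\begin{enumerate}[label=$(*)$]
\item If a non-zero subspace $U$ of a fiber of $M$ is preserved by a finite index subgroup of $\pi_1(B)$, then every element of $\pi_1(B)$ that acts trivially on $U$ acts trivially on $\V$.
\end{enumerate}
Then the rational curves $f$ for which $f^*M$ has a non-zero global section lie in a proper Zariski closed subset of $B$.
\end{thm}
Property $(*)$ holds, for example, if $M=\V\otimes\C$ is irreducible under every finite index subgroup.

\subsubsection{Spheres versus tori}
When $L$ has non-zero Floer cohomology for generic local systems and generic $q$, its potential satisfies $\chi(W_L,q)=0$. This observation is due to Auroux, Kontsevich and Seidel~\cite{Auroux}. It settles the question for even $n$, where a rational homology sphere has non-zero self-intersection. For odd $n$ it gives no information on the Lagrangians whose Floer cohomology vanishes in characteristic zero. Theorem~\ref{thm:potential} shows that their potentials still satisfy a fixed algebraic equation.

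The analogous statement for tori is false. Vianna's tori in $\cp^2$~\cite{Vianna}, multiplied by an equator, give infinitely many potentials in $\cp^2\times\cp^1$. Examples to which our theorems apply are the graph $S^{2k+1}\subset\cp^{k+1}\times\overline{\cp^{k}}$ of the Hopf map, and the copy of $\R P^3$ in $(S^2)^3$ formed by triples of unit vectors with sum zero.

\subsubsection{Topology of Lagrangians}
The known restrictions on Lagrangians in uniruled manifolds exclude certain geometries: negative curvature by Viterbo and Eliashberg~\cite{EGH}, and certain Sol manifolds by Mangolte and Welschinger~\cite{MW}. They parallel Koll\'ar's results on real threefolds~\cite{KollarNash}. Lens spaces cannot be excluded in this way, since each of them is a component of the real locus of some uniruled threefold~\cite{HM}. Theorem~\ref{thm:lens} bounds them once the ambient manifold is fixed.

\subsubsection{Rigidity of the open WDVV equations}
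The first assertion of Theorem~\ref{thm:potential} uses only the formal properties listed in Proposition~\ref{prop:ogw}. It is therefore a statement about solutions of the open WDVV equations with finitely many terms of each Maslov index. The rigidity observed in~\cite[Section~1.2]{HKSSS} comes from a restriction on denominators. Here that role is played by the fact that the invariants are Laurent polynomials in several Novikov variables.

The change of variables in Section~\ref{ssec:flat} goes back to Dubrovin's construction of superpotentials by inverting periods~\cite{Dubrovin}. Its relation to open WDVV is studied in~\cite{Almeida,PS}. The degenerate case in which the change of variables fails is treated by Kosloff~\cite{Kosloff}.

\subsubsection{Rational curves and Hodge theory}
Baldi, Klingler and Ullmo~\cite{BKU} prove finiteness theorems for Hodge loci of variations of level at least three. The variations attached to Fano threefolds have smaller level and a dense Hodge locus, so the genus of the curves has to be used. Results in which the genus of a curve restricts level structures or monodromy are proved in~\cite{HT,BT,CT,Brunebarbe}. We have not seen Theorem~\ref{thm:vhs} stated. Its proof combines an Arakelov inequality with auxiliary sections of the kind used in algebraicity criteria~\cite{Bost}. The idea of accumulating vanishing over many degenerate fibers is in the spirit of Hindry and Silverman~\cite{HS}.

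\subsection{Directions for future research}
Our argument needs $b_2\geq2$, so it says nothing about $\cp^n$ and does not apply to the Chiang Lagrangian itself. The constants we obtain are not effective. We bound the disk potential, and we do not prove that the full superpotentials are finite in number. It would be natural to remove the semisimplicity assumption, and to treat all spherical space forms by extending the open WDVV equations to local systems of higher rank.

\subsection{Outline}
Section~\ref{sec:background} collects the results we quote. Section~\ref{sec:vhs} proves Theorem~\ref{thm:vhs} and is independent of symplectic geometry. Section~\ref{sec:ssc} shows that the second structure connection of an admissible manifold satisfies the hypotheses of that theorem. Theorem~\ref{thm:potential} is proved in Section~\ref{sec:potential} and Theorem~\ref{thm:lens} in Section~\ref{sec:lens}.

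\section{Background}\label{sec:background}
Outside Section~\ref{sec:vhs}, the manifold $X$ is admissible and $r=(n+1)/2$. We write $\deg\alpha=j$ for $\alpha\in H^{2j}$, and $(\cdot,\cdot)$ for the Poincar\'e pairing. For $D\in H^2(X;\C)$, define a derivation by $\partial_Dq^\beta=(D\cdot\beta)q^\beta$. The group $\T_L=\operatorname{Hom}(\Pi,\C^*)$ is a finite \'etale cover of $\T$, and we denote the covering map by $q$.

\subsection{Open Gromov-Witten invariants}
The invariants $\ogw_{\beta,k}(\alpha_1,\ldots,\alpha_l)$ count disks with $k$ boundary point constraints. They are defined because $L$ is a spin rational homology sphere, and $[L]=0$ because $X$ has no odd cohomology. They depend on a choice of lifts of the classes of $X$ to relative classes, which we fix. Put
\begin{gather*}
w=-\sum_{\beta,k}\ogw_{\beta,k+1}\,\frac{q^\beta s^k}{k!},\qquad
\kappa(\alpha)=-\sum_{\beta,k}\ogw_{\beta,k+1}(\alpha)\,\frac{q^\beta s^k}{k!},\\
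e(\alpha,\alpha')=-\sum_{\beta,k}\ogw_{\beta,k}(\alpha,\alpha')\,\frac{q^\beta s^k}{k!}.
\end{gather*}
By monotonicity and Gromov compactness these series lie in $\C[\Pi][[s]]$. Also $w|_{s=0}=W$.

\begin{prop}\label{prop:ogw}
Let $D\in H^2$ and $\alpha\in H$.
\begin{enumerate}
\item\label{it:deg} Give $q^\beta$ degree $c_1\cdot\beta$ and give $s$ degree $1-r$. Then $w$ has degree $1$ and $\kappa(\alpha)$ has degree $\deg\alpha$.
\item\label{it:div} $\kappa(1)=1$, $\kappa(D)=\partial_Dw$, and $\partial_se(D,\alpha)=\partial_D\kappa(\alpha)$.
\item\label{it:wdvv} $\kappa(D*\alpha)=\kappa(D)\kappa(\alpha)-e(D,\alpha)\,\partial_sw$.
\end{enumerate}
\end{prop}
Part~\ref{it:deg} is the degree axiom, and part~\ref{it:div} follows from the unit, zero and divisor axioms. Part~\ref{it:wdvv} is the second open WDVV equation of~\cite[Corollary~1.6]{ST2} with the bulk variables set to zero. See~\cite[Section~2]{HKSSS} for a summary in the present notation. In~\cite{ST2} the moduli spaces are assumed regular. A construction without that assumption is given by Hirschi and Hugtenburg~\cite[Theorem~3.27]{HH}, and a geometric one for $n=3$ by Chen~\cite{Chen}.

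\subsection{Quantum cohomology}
Givental's fundamental solution~\cite{Giv98}, with the loop parameter set to $1$, is a series $S=q^{p}\sum_dq^dS_d$ of endomorphisms of $H$ such that
\begin{equation}\label{eq:S}
\partial_DS(\alpha)=S(D*\alpha),\qquad S_0=\operatorname{id}.
\end{equation}
Here $q^p$ is cup product with $\exp(\log q)$, where $\log q\in H^2$, so that $\partial_Dq^p=D\,q^p$. The sum runs over effective classes. For $d\neq0$ the $H^0$ component of $S_d(1)$ is $\langle\psi^{c_1\cdot d-2}pt\rangle_d$, which is zero if $c_1\cdot d=1$.

\begin{lm}\label{lm:simple}
For generic $q$ the eigenvalues of $c_1*$ are simple.
\end{lm}
\begin{proof}
The divisor and degree axioms give $\partial_D(c_1*)=D*-[\deg,D*]$. Let $\epsilon$ be a primitive idempotent, depending holomorphically on $q$ in a small open set, and let $\lambda_\epsilon$ be the corresponding eigenvalue of $c_1*$. Differentiate $c_1*\epsilon=\lambda_\epsilon\epsilon$ and pair with $\epsilon$. Since $(\epsilon,\epsilon)\neq0$ and $(\epsilon,[\deg,D*]\epsilon)=0$, the derivative $\partial_D\lambda_\epsilon$ is the eigenvalue of $D*$ on $\epsilon$. The algebra $(H,*)$ is generated by $H^2$, so the function $\lambda_\epsilon$ determines $\epsilon$.
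\end{proof}

\subsection{Floer cohomology}\label{ssec:floer}
Let $R$ be $\Z[\Pi]$ or $(\Z/k)[\Pi]$. The Floer cohomology $A=HF^*(L;R)$ is a unital $\Z/2$-graded $R$-algebra. We use the following standard properties~\cite{Oh,Buhovsky,BC,Zapolsky,Abouzaid,Sheridan}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} There is a multiplicative spectral sequence from $H^*(L;R)$ to $A$, natural in $R$, in which $d_j$ lowers the cohomological degree by $2j-1$. Up to sign, $d_1$ sends $x\in H^1$ to $\sum n_\beta\langle x,\partial\beta\rangle q^\beta$, and sends the point class to $\sum n_\beta\operatorname{PD}(\partial\beta)q^\beta$.
\item\label{F2} There is a unital algebra homomorphism $\CO:QH^*(X;R)\to A$ with $\CO(c_1)=W\cdot1$.
\item\label{F3} Suppose $H^*(L;R)$ is free and the spectral sequence degenerates. Then $A$ has an odd, graded symmetric trace $\int$ for which $\int zz'$ is a perfect pairing. There is a map $\OC:A\to H^*(X;R)$ with $(\OC(z),\alpha)=\int\CO(\alpha)z$. It satisfies the Cardy relation
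\[
\CO(\OC(z))=\sum_i\pm\,z_i\,z\,z_i^\vee,
\]
where $z_i,z_i^\vee$ are dual homogeneous bases and the signs depend only on parities.
\end{enumerate}
Some orientation conventions replace $W$ by $-W$ in~\ref{F2}. This is harmless, since Section~\ref{sec:lens} uses only the bounds of Theorem~\ref{thm:potential}.

\subsection{Variations of Hodge structure}
Let $\V$ be a polarizable integral variation of Hodge structure on a smooth quasi-projective variety $B$. Let $\theta$ be the Chern form of its Griffiths line bundle. It is semi-positive, and positive where the period map is an immersion.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The local system $\V\otimes\Q$ is semisimple, and its isotypic components are subvariations. For any algebraic family of varieties, the homology of the fibers is a local system over a dense Zariski open set, and it has a filtration whose graded pieces are polarizable integral variations~\cite{DeligneHodge}.
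\item\label{H2} If the underlying local system extends across a closed subvariety, so does the variation~\cite{Griffiths,Schmid}.
\item\label{H3} There is a constant $C$ such that $f^*\theta$ is at most $C$ times the hyperbolic area form whenever $f^*\V$ extends to a hyperbolic curve. If $f^*\V$ extends to $\C^*$, then $f^*\theta=0$. This is the Schwarz lemma for period maps~\cite{GS}.
\item\label{H4} Suppose $B$ has a smooth projective compactification with simple normal crossing boundary and unipotent local monodromy. Then the Griffiths bundle extends to a nef line bundle. Its degree on a curve meeting $B$ is the integral of $\theta$, and its top self-intersection is the integral of the top power of $\theta$~\cite{CKS,KollarSub}.
\item\label{H5} A variation on a product of punctured disks whose local monodromies are unipotent, with linearly independent logarithms $N_i$, has a period map that is an immersion near the origin.
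\end{enumerate}
To see~\ref{H5}, note that by the nilpotent orbit theorem~\cite{Schmid} the logarithmic partial derivatives of the period map are asymptotic to the $N_i$ modulo $F^0$. The $N_i$ have type $(-1,-1)$ for the limit mixed Hodge structure~\cite{CKS}, so they remain independent modulo $F^0$.

\section{Rational curves with invariant vectors}\label{sec:vhs}
Let $B,\V,M$ be as in Theorem~\ref{thm:vhs}. Choose a smooth projective compactification $\overline B$ with simple normal crossing boundary $Y=\bigcup_jY_j$, and an ample line bundle $\cL$ on $\overline B$. A rational curve extends to a map $f:\cp^1\to\overline B$. Write $d(f)=\deg f^*\cL\geq1$, and let $m_j(x)$ be the multiplicity of $f^*Y_j$ at $x\in\cp^1$. The letter $C$ denotes constants independent of $f$. Since $\cL^k(-Y)$ is ample for large $k$, we have
\begin{equation}\label{eq:mult}
\sum_{x,j}m_j(x)\leq C\,d(f).
\end{equation}

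\subsection{Points with non-trivial monodromy}
\begin{lm}\label{lm:arakelov}
There are $c>0$ and a proper Zariski closed subset $E\subset\overline B$ with the following property. For every rational curve $f$ not contained in $E$, the local monodromy of $f^*\V$ is non-trivial at no fewer than $c\,d(f)$ points of $\cp^1$.
\end{lm}
\begin{proof}
Let $\Sigma$ be the set of these points. By~\ref{H2}, the variation $f^*\V$ extends to $\cp^1\setminus\Sigma$. By~\ref{H3} and the Gauss-Bonnet formula,
\[
\int f^*\theta\leq C\,|\Sigma|.
\]

For a lower bound, let $B'\to B$ be a connected finite \'etale cover on which $\V/3\V$ is trivial. Local monodromies on $B'$ are then unipotent. Extend the cover to a morphism $h:\overline B'\to\overline B$, where $\overline B'$ is smooth and projective with simple normal crossing boundary. By~\ref{H4}, the extended Griffiths bundle $\mathcal G$ on $\overline B'$ is nef and big. By Kodaira's lemma, $\mathcal G^k\otimes h^*\cL^{-1}$ has a non-zero section for some $k$. Let $E$ be the image under $h$ of its zero set.

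Lift $f$ to a map $f':C'\to\overline B'$, where $C'\to\cp^1$ is a finite cover of degree $l$. If $f$ is not contained in $E$, then
\[
kl\int f^*\theta=k\deg f'^*\mathcal G\geq\deg f'^*h^*\cL=l\,d(f).\qedhere
\]
\end{proof}

\subsection{Auxiliary sections}
\begin{lm}\label{lm:aux}
Let $Z$ be an irreducible projective variety of dimension $N$ with an ample line bundle $\cH$. Let $\cA$ be a closed analytic subset of an open subset of $Z$, with $\dim\cA<N$. Let $K\subset\cA$ be a compact analytic subset. Then for every $\nu\geq1$ there are $k\geq1$ and a non-zero $\sigma\in H^0(Z,\cH^k)$ such that, for every holomorphic germ $u:(\C,0)\to(\cA,K)$, the section $u^*\sigma$ vanishes at $0$ to order at least $\nu k$.
\end{lm}
\begin{proof}
Let $I\subset\mathcal O_{\cA}$ be the ideal sheaf of $K$. By Chow's theorem and GAGA, $K$ is projective and the normal cone of $K$ in $\cA$ is algebraic. The projective completion
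\[
Q=\operatorname{Proj}_K\Bigl(\bigl(\textstyle\bigoplus_jI^j/I^{j+1}\bigr)[t]\Bigr)
\]
of this cone has dimension at most $N-1$. For large $m$, the direct image of $\mathcal O_Q(m-1)$ on $K$ is $\bigoplus_{j<m}I^j/I^{j+1}$. So, for fixed $\nu$ and $k\to\infty$,
\[
h^0\bigl(\cA,\cH^k\otimes\mathcal O_\cA/I^{\nu k}\bigr)\leq h^0\bigl(Q,\mathcal O_Q(\nu k-1)\otimes\cH^k\bigr)=O(k^{N-1}).
\]
On the other hand, $h^0(Z,\cH^k)$ grows like $k^N$. For large $k$ there is therefore a non-zero section whose restriction to $\cA$ lies in $I^{\nu k}\cH^k$. Since $u^*I$ is contained in the maximal ideal, this section has the required property.
\end{proof}

\subsection{Counting degenerate points}
\begin{proof}[Proof of Theorem~\ref{thm:vhs}]
Suppose that the rational curves $f$ for which $f^*M$ has a non-zero section $\delta$ are Zariski dense.

\emph{Step 1: lifting the curves.}
Let $\cM$ be the Deligne extension of $M$ to $\overline B$~\cite{DeligneED}. It is an algebraic vector bundle with a logarithmic connection. Let $\pi:\mathbb P(\cM)\to\overline B$ be the bundle of lines in $\cM$, and fix an ample line bundle of the form $\cH=\mathcal O(1)\otimes\pi^*\cL^{k_0}$.

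The section $\delta$ is a meromorphic section of $f^*\cM$. It has neither zeros nor poles over $B$, and it defines a lift $\tilde f:\cp^1\to\mathbb P(\cM)$. Its order at $x$ is minus an eigenvalue of the residue $\sum_jm_j(x)\operatorname{Res}_{Y_j}$. The residues $\operatorname{Res}_{Y_j}$ commute, and their eigenvalues lie in a fixed finite set. The degree of $\tilde f^*\mathcal O(-1)$ is the sum of the orders of $\delta$. So~\eqref{eq:mult} gives
\begin{equation}\label{eq:height}
\deg\tilde f^*\cH\leq C\,d(f).
\end{equation}
The Zariski closure of the union of all the lifts has an irreducible component $Z$ that dominates $\overline B$. The lifts contained in $Z$ are Zariski dense in $Z$. From now on we consider only these.

\emph{Step 2: types of degenerate points.}
Let $f$ be a curve not contained in $E$. By~\eqref{eq:mult} there is a constant $C_1$ such that at most $\frac c2d(f)$ points satisfy $\sum_jm_j(x)>C_1$. So by Lemma~\ref{lm:arakelov} there are at least $\frac c2d(f)$ points $x$ at which $f^*\V$ has non-trivial monodromy and $\sum_jm_j(x)\leq C_1$.

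The \emph{type} of such a point is the pair $\tau=(m,Y')$. Here $m=(m_j(x))_j$, and $Y'$ is the connected component of $\bigcap_{m_j>0}Y_j$ that contains $f(x)$. Only finitely many types occur as $f$ varies.

Fix a type $\tau$ that occurs. In a small coordinate polydisk around a point of $Y'$, the complement of $Y$ has abelian fundamental group. It contains a well-defined element $g_\tau$ that winds $m_j$ times around each $Y_j$. Since $Y'$ is connected, all these elements are conjugate in $\pi_1(B)$, and they act non-trivially on $\V$. The vectors of $M$ fixed by $g_\tau$ form a local subsystem on the complement of $Y$ in the polydisk. Its Deligne extension is a subbundle of $\cM$. These subbundles agree near $Y'$ on overlaps. They define a holomorphic subbundle $\cU_\tau\subset\cM$ over a neighborhood of $Y'$. Put
\[
\cA_\tau=Z\cap\mathbb P(\cU_\tau),\qquad K_\tau=\cA_\tau\cap\pi^{-1}(Y').
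\]
The set $K_\tau$ is compact. The section $\delta$ is single-valued, so at a point $x$ of type $\tau$ the lift $\tilde f$ is a germ $(\cp^1,x)\to(\cA_\tau,K_\tau)$.

\emph{Step 3: $\dim\cA_\tau<\dim Z$ near $K_\tau$.}
Otherwise $\cA_\tau$ contains a non-empty open subset of $Z$ lying over one of the polydisks. This subset contains a smooth point $z\in\pi^{-1}(B)$ at which $\pi|_Z$ is a submersion. Choose an irreducible locally closed algebraic subvariety $B''\subset Z$ through $z$ that is \'etale over $B$. Choose a non-zero rational section $\sigma_0$ of the tautological line bundle on $B''$, and regard it as a section of $\pi^*\cM$.

Over a dense Zariski open subset of $B''$, the section $\sigma_0$ and its iterated covariant derivatives span a non-zero algebraic subbundle preserved by the connection. Its fibers are preserved by the image of the fundamental group of that open subset, which has finite index in $\pi_1(B)$. Near $z$, the section $\sigma_0$ lies in the flat subbundle $\cU_\tau$, and hence so do its derivatives. So we obtain a subspace $U$ as in $(*)$ on which $g_\tau$ acts trivially. Then $g_\tau$ acts trivially on $\V$, which is a contradiction.

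\emph{Step 4: conclusion.}
Let $t$ be the number of types and let $\nu\geq1$. By Step 3, after shrinking $\cA_\tau$ around $K_\tau$, Lemma~\ref{lm:aux} gives a non-zero section $\sigma_\tau\in H^0(Z,\cH^{k_\tau})$ for each type. Choose a lift $\tilde f$ that is contained neither in $\pi^{-1}(E)$ nor in the zero set of any $\sigma_\tau$. The section $\tilde f^*\sigma_\tau$ vanishes to order at least $\nu k_\tau$ at each point of type $\tau$. By~\eqref{eq:height} there are at most $C\,d(f)/\nu$ such points. Therefore
\[
\frac c2\,d(f)\leq\frac{tC}{\nu}\,d(f).
\]
The constants $c,t,C$ do not depend on $\nu$, so this fails for large $\nu$.
\end{proof}

\section{The second structure connection}\label{sec:ssc}
\subsection{The equations}
Let $\widehat B=\{(\lambda,q)\in\C\times\T:\chi(\lambda,q)\neq0\}$. For an integer $a$, consider the following equations for a function $y$ on $\widehat B$ with values in the dual space $H^\vee$. A prime denotes $\partial_\lambda$.
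\begin{align}
\partial_Dy(\alpha)&=-y'(D*\alpha),\label{eq:D}\\
y'\bigl((\lambda-c_1*)\alpha\bigr)&=(\deg\alpha-a)\,y(\alpha).\label{eq:L}
\end{align}
Given~\eqref{eq:D}, equation~\eqref{eq:L} is equivalent to the homogeneity condition
\begin{equation}\label{eq:hom}
(\lambda\partial_\lambda+\partial_{c_1})\,y(\alpha)=(\deg\alpha-a)\,y(\alpha).
\end{equation}
These equations define a flat connection of rank $\dim H$, the second structure connection~\cite{Dubrovin}. Let $M_a$ be its local system of solutions. Differentiation gives maps $\partial_\lambda:M_a\to M_{a+1}$.

Identify $H^\vee$ with $H$ by Poincar\'e duality. The operators $D*$ are symmetric, and $\mu=\deg-\frac n2$ is antisymmetric. Equation~\eqref{eq:L} becomes
\begin{equation}\label{eq:vec}
(\lambda-c_1*)\,y'=\bigl(\tfrac n2-a-\mu\bigr)y.
\end{equation}
Let $y\in M_a$ and $z\in M_{n+1-a}$. Using~\eqref{eq:D},~\eqref{eq:vec} and $\partial_D(c_1*)=D*-[\mu,D*]$, one finds that $(y,(\lambda-c_1*)z)$ is constant. So $M_a$ and $M_{n+1-a}$ are dual local systems.

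Put $M=M_{n+1}$ and $B=\{q\in\T:\chi(1,q)\neq0\}$. The map $(\lambda,q)\mapsto(\lambda,\lambda^{-c_1}q)$ identifies $\widehat B\cap\{\lambda\neq0\}$ with $\C^*\times B$. By~\eqref{eq:hom}, the monodromy along $\C^*$ is trivial. So $M$ is the pull-back of a local system on $B$, which we also denote by $M$.

\subsection{Solutions near the large radius limit}
For homogeneous $\alpha$, put
\[
I_a(\alpha)=\sum_dq^{d+p}\,\lambda^{\deg\alpha-a-c_1\cdot d-c_1}\,\Gamma(a-\deg\alpha+c_1\cdot d+c_1)\,S_d(\alpha)\in H.
\]
Here $\Gamma$ is Euler's function, expanded in powers of the nilpotent class $c_1$. The series is defined for $a\geq n+1$. Since $x\Gamma(k+x)$ is holomorphic at $x=0$ for every integer $k$, the series $c_1I_a$ is defined for every $a$.

By~\eqref{eq:S} and the identity $\Gamma(x+1)=x\Gamma(x)$, these series satisfy~\eqref{eq:D} and~\eqref{eq:hom}, and $-\partial_\lambda I_a=I_{a+1}$. Equation~\eqref{eq:L} has a regular singularity at $\lambda=\infty$, so the series converge when $|\lambda|$ exceeds the spectral radius of $c_1*$. The terms with $d=0$ show, by descending induction on degree, that $\ell\circ I_{n+1}\neq0$ for every non-zero $\ell\in H^\vee$. Hence $\ell\mapsto\ell\circ I_{n+1}$ identifies $H^\vee$ with a fiber of $M$.

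Choose a basis $D_1,\ldots,D_\rho$ of $H^2(X;\Z)$ consisting of ample classes, and let $q_1,\ldots,q_\rho$ be the corresponding coordinates on $\T$. For small $\varepsilon$, the region $0<|q_i|<\varepsilon$ lies in $B$. We place the base point there. The loop around $q_i=0$ acts by $\ell\mapsto\ell\circ e^{2\pi\sqrt{-1}D_i}$. Up to a constant factor its logarithm is $N_i:\ell\mapsto\ell(D_i\,\cdot)$.

Let $\ell_0\in H^\vee$ be the projection to $H^0$, and put $y_0=\ell_0\circ I_{n+1}$. Then
\begin{equation}\label{eq:y0}
y_0(1)=(-\partial_\lambda)^n\varpi\neq0.
\end{equation}
Let $V\subset M$ be the local subsystem generated by $y_0$.

\begin{lm}\label{lm:socle}
Every non-zero subspace $U$ of the fiber of $M$ that is preserved by a finite index subgroup of $\pi_1(B)$ contains $V$. In particular, $V$ is irreducible.
\end{lm}
\begin{proof}
The subspace $U$ is preserved by a power of each of the unipotent loops above, and hence by each $N_i$. The $N_i$ are commuting and nilpotent, so they have a common non-zero null vector in $U$. Since $H$ is generated by $H^2$, this vector is a multiple of $\ell_0$. Thus $y_0\in U$. The same argument applies to $g^{-1}U$ for every $g\in\pi_1(B)$. So $gy_0\in U$ for every $g$.
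\end{proof}

\subsection{Vanishing cycles}
\begin{lm}\label{lm:indep}
The operators $N_1,\ldots,N_\rho$ are linearly independent on $V$.
\end{lm}
\begin{proof}
Fix $q$ such that $c_1*$ has simple eigenvalues, as allowed by Lemma~\ref{lm:simple}. Let $\lambda_c$ be an eigenvalue and $\epsilon$ an eigenvector. Since $(\epsilon,\mu\epsilon)=0$, the residue of~\eqref{eq:vec} at $\lambda_c$ has rank one and trace $\frac n2-a$. This trace is not an integer, because $n$ is odd. So the local monodromy of $M_a$ is a reflection. Its invariant solutions are holomorphic at $\lambda_c$, and its $(-1)$-eigenspace is spanned by a solution
\[
\gamma_a=(\lambda-\lambda_c)^{\frac n2-a}\bigl(\epsilon+O(\lambda-\lambda_c)\bigr).
\]
The derivative $\partial_\lambda\gamma_a$ is a non-zero multiple of $\gamma_{a+1}$.

As a function of $\lambda$, the solution $y_0$ is non-zero and tends to zero at infinity. So it is not entire, and one of these reflections moves it. For that reflection, $\gamma_{n+1}\in V$. The duality between $M_0$ and $M$ is monodromy invariant, so $\gamma_0$ pairs non-trivially with $\gamma_{n+1}$.

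Consider the local subsystem of $M_0$ generated by $\gamma_0$. Its annihilator in $M$ does not contain $V$, so it vanishes by Lemma~\ref{lm:socle}. Thus $\gamma_0$ generates $M_0$. It follows that $\gamma_{n+1}$ generates $\partial_\lambda^{n+1}M_0$, and hence
\[
\partial_\lambda^{n+1}M_0\subset V.
\]

For $\ell\in H^\vee$, the solution $\ell\circ c_1I_{n+1}$ equals $(-\partial_\lambda)^{n+1}(\ell\circ c_1I_0)$, so it lies in $V$. Suppose $\sum b_iN_i$ vanishes on $V$, and put $D=\sum b_iD_i$. Then $\ell(c_1D)=0$ for all $\ell$, so $c_1D=0$. Since $n\geq3$, the hard Lefschetz theorem gives $D=0$.
\end{proof}

\subsection{The Hodge structure}
\begin{prop}\label{prop:hyp}
There is a variation $\V$ on $B$ such that $B,\V,M$ satisfy the hypotheses of Theorem~\ref{thm:vhs}.
\end{prop}
\begin{proof}
By Definition~\ref{dfn:adm}\ref{it:mirror}, for large $\lambda$ the function $\varpi$ is a constant multiple of the integral of $d\log x/(\lambda-f_q(x))$ over the unit torus. So over a dense Zariski open subset of $\widehat B$, its analytic continuations span a subquotient of the local system formed by the homology of the varieties $\{x:f_q(x)\neq\lambda\}$. By~\eqref{eq:y0} and the irreducibility of $V$, the map $y\mapsto y(1)$ identifies $V$ with a quotient of this span.

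Restrict to a generic slice $\lambda=\text{const}$, which we identify with $B$. By~\ref{H1}, over a dense Zariski open subset of $B$ the local system $V$ is a direct summand of the complexification of a polarizable integral variation. Let $\V$ be the isotypic component over $\Q$ whose complexification contains $V$. Then $\V\otimes\C$ is a direct sum of conjugates of $V$ under automorphisms of $\C$. In particular, a loop acts trivially on $\V$ if and only if it acts trivially on $V$. So $\V$ extends to $B$ by~\ref{H2}, and property $(*)$ follows from Lemma~\ref{lm:socle}.

The loops around $q_i=0$ act unipotently on $\V$. Their logarithms are linearly independent by Lemma~\ref{lm:indep}. By~\ref{H5}, the period map is an immersion at some point.
\end{proof}

\section{Disk potentials}\label{sec:potential}
\subsection{The invariant vector of a Lagrangian}\label{ssec:flat}
\begin{lm}\label{lm:flat}
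Let $\T^0$ be a connected component of $\T_L$ on which $\chi(W,q)$ does not vanish identically. Then there is a dense Zariski open subset $O\subset\T^0$ such that the pull-back of $M$ by $(W,q):O\to\widehat B$ has a non-zero global section.
\end{lm}
\begin{proof}
Write $w_s=\partial_sw$. Suppose that $w_s|_{s=0}$ vanishes on $\T^0$. Then Proposition~\ref{prop:ogw} gives $\kappa(c_1*\alpha)=W\kappa(\alpha)$ and $\kappa(1)=1$ at $s=0$. So $W$ is an eigenvalue of $c_1*$, contrary to assumption. Hence
\[
O=\{\chi(W,q)\neq0,\ w_s|_{s=0}\neq0\}\subset\T^0
\]
is dense. Over $O$, the equation $\lambda=w$ identifies formal power series in $s$ with formal power series in $\lambda-W$. Define
\[
y(\alpha)=\frac{\kappa(\alpha)}{w_s},
\]
regarded as a power series in $\lambda-W$ with coefficients regular on $O$.

We claim that $y$ satisfies~\eqref{eq:D} and~\eqref{eq:L} with $a=r$. In the coordinates $(s,q)$, the derivative $\partial_\lambda$ is $w_s^{-1}\partial_s$. The derivative $\partial_D$ at fixed $\lambda$ is $\partial_D-\kappa(D)w_s^{-1}\partial_s$. So the left side of~\eqref{eq:D} is
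\[
\frac{\partial_D\kappa(\alpha)}{w_s}-\frac{\kappa(\alpha)\,\partial_Dw_s}{w_s^2}-\frac{\kappa(D)}{w_s}\,\partial_sy(\alpha).
\]
By Proposition~\ref{prop:ogw}\ref{it:wdvv}, we have $y(D*\alpha)=\kappa(D)y(\alpha)-e(D,\alpha)$. Using Proposition~\ref{prop:ogw}\ref{it:div}, we obtain
\[
y'(D*\alpha)=\frac1{w_s}\Bigl(\partial_Dw_s\cdot y(\alpha)+\kappa(D)\,\partial_sy(\alpha)-\partial_D\kappa(\alpha)\Bigr).
\]
The two expressions sum to zero, which proves~\eqref{eq:D}. By Proposition~\ref{prop:ogw}\ref{it:deg}, the coordinate $\lambda$ has degree $1$ and $y(\alpha)$ has degree $\deg\alpha-r$. This is~\eqref{eq:hom}, and the claim follows.

The derivative $y^{(k)}=\partial_\lambda^ky$ solves the equations with $a=r+k$. Since $2r=n+1$, the restriction of $y^{(r)}$ to $\lambda=W$ is a global section of the pull-back of $M$.

Suppose this section is zero. Then $y^{(r)}=0$ by~\eqref{eq:L}, since $\chi(W,q)\neq0$ on $O$. We show by descending induction on $k\leq r$ that $y^{(k)}(\alpha)=0$ whenever $\deg\alpha<r+k$. Indeed,
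\[
(\deg\alpha-r-k)\,y^{(k)}(\alpha)=y^{(k+1)}\bigl((\lambda-c_1*)\alpha\bigr),
\]
and $(\lambda-c_1*)\alpha$ involves only classes of degree at most $\deg\alpha+1$. Taking $k=0$ gives $y(1)=0$. This contradicts $y(1)=1/w_s$.
\end{proof}

\subsection{Finiteness}
\begin{proof}[Proof of Theorem~\ref{thm:potential}]
By Proposition~\ref{prop:hyp} and Theorem~\ref{thm:vhs}, there is a non-zero Laurent polynomial $P_1$ on $\T$ that vanishes on every rational curve in $B$ along which $M$ has a non-zero section. For $k$ large, put
\[
P(\lambda,q)=\lambda^k\,P_1(\lambda^{-c_1}q)\,\chi(\lambda,q).
\]
This is a non-zero polynomial divisible by $\lambda\chi$, and it depends only on $X$.

Let $\T^0$ be a component of $\T_L$. If $W\chi(W,q)$ vanishes on $\T^0$, so does $P(W,q)$. Otherwise, take $O$ as in Lemma~\ref{lm:flat}, remove the zeros of $W$, and consider
\[
\phi:O\to B,\qquad\phi=W^{-c_1}q.
\]
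The local system $\phi^*M$ has a non-zero global section. The map $q$ is finite, and $q=W^{c_1}\phi$. So the image of $\phi$ has dimension at least $\rho-1\geq1$. Now $O$ is isomorphic to a Zariski open subset of $\C^\rho$, and the restriction of $\phi$ to a generic line is a rational curve. Hence $P_1\circ\phi=0$. This proves that $P(W,q)=0$ on all of $\T_L$.

For the remaining assertions, put $\Gamma=H_1(L;\Z)$. A class $\beta\in\Pi$ is determined by $\partial\beta\in\Gamma$ and by its image in $H_2(X;\Q)$. For $b\in H_2(X;\Q)$, define
\[
W_b=\sum_{\beta\mapsto b}n_\beta\,[\partial\beta]\in\Z[\Gamma].
\]
For each character $\xi$ of $\Gamma$, the entire function
\[
v\mapsto\sum_bW_b(\xi)\,e^{v\cdot b},\qquad v\in H^2(X;\C),
\]
is a root of $P(\,\cdot\,,e^v)$. There are only finitely many entire roots. So there are finite sets $\mathcal E\subset H_2(X;\Q)$ and $\mathcal S\subset\C$, independent of $L$, such that $W_b=0$ for $b\notin\mathcal E$ and $W_b(\xi)\in\mathcal S$ for all $b$ and $\xi$. Parseval's identity gives
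\[
\sum_\beta|n_\beta|\leq\sum_\beta n_\beta^2\leq|\mathcal E|\max_{z\in\mathcal S}|z|^2.
\]

The values $W_b(\xi)$ are cyclotomic integers, so we may assume that $\mathcal S\subset\Q(e^{2\pi\sqrt{-1}/N})$ for some $N$ independent of $L$. Let $k\equiv1\pmod N$ be prime to $|\Gamma|$. Then $W_b(\xi^k)$ is the image of $W_b(\xi)$ under a Galois automorphism that fixes $\mathcal S$, so $W_b(\xi^k)=W_b(\xi)$ for all $\xi$. Thus the support of $W_b$ is preserved by multiplication by $k$. An element of order $l$ has at least $\varphi(l)/\varphi(N)$ distinct such multiples, where $\varphi$ is Euler's totient. The support has bounded size, so $l$ is bounded. Therefore $\Gamma_0$ is generated by a bounded number of elements of bounded order.
\end{proof}

\section{Lens spaces}\label{sec:lens}
In this section, \emph{bounded} means bounded in terms of $X$ alone. Put $F=\chi(W,q)\in\Z[\Pi]$. By Theorem~\ref{thm:potential}, the coefficients of $F$ are bounded. The same holds for any fixed polynomial in $W$ with coefficients in $\Z[H_2(X;\Z)]$. By the Cayley-Hamilton theorem and~\ref{F2},
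\begin{equation}\label{eq:kill}
F\cdot HF^*(L;R)=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lens}\ref{it:exp}]
Orientable three-manifolds are spin, so Theorem~\ref{thm:potential} applies. Take $R=\Z[\Pi]$. We have $H^1(L;\Z)=0$ and $H^2(L;\Z)\simeq\Gamma=H_1(L;\Z)$. In the spectral sequence~\ref{F1}, every differential vanishes on $H^2$. The only differential with values in $H^2$ is $d_1$, and its image lies in $\Gamma_0\otimes\Z[\Pi]$. So $(\Gamma/\Gamma_0)\otimes\Z[\Pi]$ is a subquotient of $HF^*(L;R)$. By~\eqref{eq:kill}, every coefficient of $F$ annihilates $\Gamma/\Gamma_0$. Some coefficient is non-zero and bounded, and $|\Gamma_0|$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lens}\ref{it:lens}]
Let $L$ be a spin Lagrangian lens space with fundamental group $\Z/m$, and let $k$ be the index of $\Gamma_0$. There are finitely many lens spaces of given dimension and order, and $|\Gamma_0|$ is bounded. So it suffices to bound $k$. We may assume $k>1$. Take $R=(\Z/k)[\Pi]$ and $A=HF^*(L;R)$.

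The module $H^*(L;\Z/k)$ is free with basis $u^j,xu^j$ for $0\leq j<r$. Here $x\in H^1$ is the quotient map $\Z/m\to\Z/k$, and $u$ is the reduction of a generator of $H^2(L;\Z)$. We have $d_1x=0$, because $x$ vanishes on $\Gamma_0$. We have $d_1u=0$, by naturality and because $H^1(L;\Z)=0$. The higher differentials vanish on $x$ and $u$ for degree reasons. So the spectral sequence degenerates, and $A$ is a free $R$-module. Its even part $A^0$ has a basis $1,\tilde u,\ldots,\tilde u^{r-1}$, where $\tilde u$ is a lift of $u$. In particular, $A^0$ is commutative and has rank $r\geq2$.

If $F\neq0$ in $\Z[\Pi]$, then~\eqref{eq:kill} shows that $k$ divides a non-zero coefficient of $F$, and we are done.

Suppose now that $F=0$ in $\Z[\Pi]$. Write $\chi(\lambda,q)=(\lambda-W)\,\chi_1(\lambda)$ with $\chi_1\in\Z[\Pi][\lambda]$. Put
\[
G=\chi_1(W)\in\Z[\Pi],\qquad\epsilon=\chi_1(c_1)\in QH^*(X;\Z[\Pi]).
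\]
By Lemma~\ref{lm:simple}, at the generic point of each component of $\T_L$ the eigenvalue $W$ is simple. So $G$ does not vanish there, and $\epsilon$ spans the eigenline. It follows that $G^2\neq0$ in $\Z[\Pi]$. It also follows that $\epsilon*\alpha$ is proportional to $\epsilon$ for every $\alpha$. Pairing with $1$ determines the factor and gives
\[
(\epsilon,1)\;\epsilon*\alpha=(\epsilon,\alpha)\,\epsilon.
\]
This identity holds over $\Z[\Pi]$, because that ring embeds in the functions on $\T_L$. Hence it holds over $R$.

Apply $\CO$, using $\CO(\epsilon)=G\cdot1$, and take $\alpha=\OC(z)$ for $z\in A$. By~\ref{F3} we have $(\epsilon,\OC(z))=G\int z$. Therefore
\begin{equation}\label{eq:cardy}
(\epsilon,1)\,G\;\CO(\OC(z))=G^2\Bigl(\int z\Bigr)\cdot1.
\end{equation}

Next, $\tilde u$ is central in $A$. Indeed, for $z$ odd and $z'$ even, the symmetry of the trace gives
\[
\int(\tilde uz-z\tilde u)z'=\int z(z'\tilde u-\tilde uz')=0.
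\]
For $z'$ odd the left side vanishes by parity. The pairing is perfect, so $\tilde uz=z\tilde u$.

The Cardy relation now shows that $\CO(\OC(\tilde uz))=\tilde u\,\CO(\OC(z))$. Choose a homogeneous $z$ with $\int z=1$, and apply~\eqref{eq:cardy} to $z$ and to $\tilde uz$. We obtain
\[
G^2\,\tilde u=G^2\Bigl(\int\tilde uz\Bigr)\cdot1.
\]
Since $1$ and $\tilde u$ are part of a basis, $G^2=0$ in $R$. So $k$ divides every coefficient of $G^2\in\Z[\Pi]$. These coefficients are bounded and not all zero. Hence $k$ is bounded.
\end{proof}

\end{document}
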